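\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\Ga}{\mathbb{G}_{a}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\rg}{\mathbb{R}\Gamma}
\newcommand{\Map}{\mathbf{Map}}
\newcommand{\Spec}{\mathbf{Spec}}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

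\begin{document}

\title[Purity for commutative group stacks]{Purity for commutative group stacks and local jacobians over a base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
In \cite{To23} To\"en obtains Grothendieck's complex of local generalized jacobians from the algebraic homology of a smooth variety over a perfect field, and leaves open the purity theorem needed over a general base. We prove such a theorem. If $X$ is smooth over a noetherian scheme $S$, and $Z\subset X$ is closed of codimension at least $d$ in each fiber, then $H^i_{Z,fppf}(X,E)=0$ for $i<d-n$ and for every flat commutative Artin group $n$-stack $E$ of finite presentation over $S$. There is no condition on the singularities or the characteristics of $S$, and $E$ need not be affine, separated or torsion. The main step is the $\PP^1$-homotopy invariance of flat cohomology with these coefficients. In a last part we deduce the existence of the complex of local jacobians over any noetherian base.
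\end{abstract}

\tableofcontents

\section*{Introduction}

The subject of this work is purity for flat cohomology in families. In a letter to Serre, Grothendieck attaches to a smooth variety $X$ a complex $J_*(X)$ of commutative pro-algebraic groups \cite[page 109]{GS}. To\"en shows in \cite{To23} that $J_*(X)$ is a truncation of the \emph{algebraic homology} of $X$, the universal object for cohomology with coefficients in commutative group stacks. Both constructions depend on the vanishing of $H^i_x(X,G)$ for $i$ smaller than the codimension of $x$. Over a perfect field this follows, case by case, from the structure theory of algebraic groups. Over a general base there is no such theory, and the homotopy sheaves of a group stack are not even representable. The introduction of \cite{To23} singles out purity with coefficients in group stacks as the missing ingredient. Our main result provides it for flat coefficients (see Corollary \ref{c-pur}).

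\begin{thm}\label{ti1}
Let $X$ be a smooth scheme of finite type over a noetherian scheme $S$, and let $Z\subset X$ be a closed subset of codimension at least $d$ in each fiber. For every commutative group object $E$ in Artin $n$-stacks, flat and of finite presentation over $S$, we have
$$H^i_{Z,fppf}(X,E)=0 \qquad \text{for } i<d-n.$$
In particular $H^i_{Z,fppf}(X,G)=0$ for $i<d$ and every flat commutative group algebraic space $G$ of finite presentation over $S$.
\end{thm}

Thus sections of $G$ extend uniquely across $Z$ when $d\geq 2$, torsors when $d\geq 3$, and classes of gerbes when $d\geq 4$. These are analogues, in all degrees, of Weil's extension theorem and of the theorem of Ramanujam and Samuel. The bound is optimal. The theorem has the following local form (see Corollary \ref{c-loc}), which applies for instance to $R\to R[[t_1,\dots,t_d]]$ for $R$ complete, and to unramified regular local rings.

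\begin{thm}\label{ti2}
Let $R\to A$ be a regular local morphism of noetherian local rings, and $G$ a flat commutative group scheme of finite type over $R$. Then $H^i_{\fm_A}(A,G)=0$ for $i<\dim A-\dim R$. If $R$ is a discrete valuation ring and $G$ is separated, this holds for $i<\dim A$.
\end{thm}

We deduce purity from the following statement about the projective line (see Corollary \ref{c-P1}, which also allows supports).

\begin{thm}\label{ti3}
For $S$ and $E$ as in Theorem \ref{ti1}, the sections $0$ and $\infty$ induce the same morphism $H^i_{fppf}(\PP^1_S,E)\to H^i_{fppf}(S,E)$ for all $i$.
\end{thm}

The difficulty comes from the singularities of $S$. Already for $\Gm$ the higher cohomology groups are then not torsion, so that proper base change does not control them. We argue by induction on the dimension of $S$. Elkik's approximation theorem, together with dilatations, reduces the question to the elementary constituents of the generic fiber of $E$. The serious cases are those of $\Gm$ and of abelian varieties. For these we write a cohomology class as a cocycle on a complex of curves, and factor it through a complex of smooth models of their generalized jacobians. This replaces a cohomology class by a morphism of complexes of group schemes, on which the induction hypothesis can act.

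As an application we define algebraic homology over a noetherian base, filter it by the codimension of supports in the fibers, and obtain the following result (see Theorem \ref{t-jac}).

\begin{thm}\label{ti4}
If $X$ is smooth of finite type over $S$, the $d$-th graded piece of $\HH^{alg}(X/S)$ is $d$-connective. The lowest homotopy objects of the graded pieces form a complex $J_*(X/S)$. Over a perfect field, its terms corepresent the same functors on algebraic groups as those of Grothendieck's complex.
\end{thm}

We now describe the relations with earlier work. Over a perfect field, Theorem \ref{ti1} is essentially \cite[\S 1.2 and \S 3.1]{To23}, and for the Nisnevich topology Saito proves purity for all reciprocity sheaves \cite{Sa}. Relative purity for locally constant torsion sheaves of invertible order is in \cite[XVI]{SGA4}. The classical results in low degrees mentioned above can be found in \cite[\S 4.4]{BLR} and \cite[21.14]{EGA}, and Guo and Liu study torsors over Pr\"ufer bases in \cite{GL}. The closest general result is the theorem of \v{C}esnavi\v{c}ius and Scholze \cite{CS}, which treats finite flat group schemes over local complete intersections. Neither theorem contains the other: theirs is absolute, while ours allows arbitrary flat coefficients and arbitrary singularities of the base. To our knowledge Theorem \ref{ti1} is new in higher degrees even for $\Gm$.

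For $\mu_{p^n}$ and for groups of height one, Theorem \ref{ti3} follows from the projective bundle formulas of \cite{BL} and \cite{BO}, which we do not use. A non-abelian statement of the same kind, for constant groups, appears in \cite{BCS}. The passage from the projective line to local cohomology is the effacement argument of Gabber, as presented in \cite{CTHK}. The use of generalized jacobians of relative curves to study cohomology goes back to Deligne \cite[XVIII]{SGA4}.

Our results have some limitations. As in \cite{CS}, purity means here the vanishing in low degrees only. The coefficients are flat, except over a discrete valuation ring. Finally, the terms of $J_*(X/S)$ belong to the heart of a t-structure. We do not claim that they are pro-systems of flat group schemes, and we do not extend the computation of naive ext-groups of \cite{To23}.

\section{Flat commutative group stacks}

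All groups are commutative, and cohomology is taken for the fppf topology unless otherwise stated. Base schemes are noetherian, except in the last assertion of Corollary \ref{c-pur}.

\subsection{The category of coefficients}\label{s-coef}

Let $\D(S)$ be the derived $\infty$-category of abelian sheaves on the big fppf site of $S$. Its connective objects are called \emph{group stacks}, and $\pi_q(E)$ denotes the cohomology sheaf of $E$ in degree $-q$. By an Artin stack we mean an Artin $n$-stack for some $n$. \emph{Finite presentation} means locally of finite presentation and strongly quasi-compact in the sense of \cite{TV}.

\begin{df}
A group stack is \emph{flat} (resp. \emph{smooth}) if its underlying stack is an Artin stack of finite presentation which is flat (resp. smooth) over $S$. We denote by $\cC_S\subset \D(S)$ the full subcategory of all $E$ such that $E[m]$ is a flat group stack for some $m$.
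\end{df}

We use the main theorem of \cite{To11}: a stack with a flat atlas of finite presentation has a smooth atlas. It shows that the cone of a morphism $E'\to E$ of flat group stacks is flat. This cone is covered by $E$ for the fppf topology, so it is smooth if $E$ is. In particular $E'[1]$ is smooth. Hence $\cC_S$ is stable, and each of its objects is a shift of a smooth group stack.

If $E$ is smooth and $i>0$, the morphism $S\to E[i]$ is smooth and surjective, so $H^i(A,E)=0$ for $A$ strictly henselian. The cohomology of $E$ is therefore the \'etale hypercohomology of the connective complex $V\mapsto E(V)$. Since the stacks $E[i]$ are of finite presentation, cohomology commutes with filtered limits of quasi-compact and quasi-separated schemes along affine morphisms.

A sheaf on the small \'etale site of $S$ also defines an object of $\D(S)$, whose fppf and \'etale cohomologies agree. We let $\cA_S\subset\D(S)$ be the smallest stable subcategory, closed under retracts, which contains $\cC_S$ and the constructible \'etale sheaves of $\ZZ$-modules.

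\subsection{Reminders on presentations and henselian pairs}\label{s-pres}

We use two classical facts (see \cite{El} and \cite[\S 5.4]{GR}). Whether a pair $(B,\fa)$ is henselian depends only on the non-unital ring $\fa$. For a henselian pair, every $B/\fa$-point of a smooth affine $B$-scheme lifts to $B$. We also need the uniform version of Elkik's approximation theorem \cite[Prop. 5.4.13]{GR}.

\begin{lem}\label{l-elkik}
Let $Y'\to Y$ be a morphism of affine schemes of finite type over a noetherian ring $R$, which is smooth after inverting $f\in R$. There is an integer $h$ with the following property. Let $A$ be an $R$-algebra without $f$-torsion and henselian along $f$, let $y\in Y(A)$ and let $n>2h$. Then any lift of $y$ to $Y'(A/f^n)$ agrees modulo $f^{n-h}$ with a lift of $y$ to $Y'(A)$.
\end{lem}

Let $E$ be a group stack over $R$ whose underlying stack is Artin of finite presentation, but not necessarily flat. By a theorem of Pridham \cite[\S 4]{Pr}, there is a smooth hypercover $Z_\bullet\to E$ by a simplicial affine scheme of finite type in each degree. This means that the matching morphisms
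$$Z_k\longrightarrow Z(\partial\Delta^k)\times_{E^{\partial\Delta^k}}E$$
are smooth and surjective. The morphisms $Z_k\to Z(\Lambda^k_j)$ to the schemes of horns are then smooth and surjective as well.

Let $A$ be a strictly henselian local $R$-algebra and $\fa$ a proper ideal. By these two properties, $Z_\bullet(A)\to Z_\bullet(A/\fa)$ is a Kan fibration of Kan complexes which models $E(A)\to E(A/\fa)$. We denote by $E(A,\fa)$ the fiber of the latter at $0$. If $z\in Z_0(A)$ lifts $0$, we get
\begin{equation}\label{e-fib}
E(A,\fa)\simeq Z_\bullet(A,\fa),
\end{equation}
where the right hand side consists of the simplices congruent modulo $\fa$ to a degeneracy of $z$.

\section{Models of group schemes}

In this section $R$ is a noetherian domain with fraction field $K$, and $S=\Spec\, R$. For $f\in R$ we write $Y[1/f]$ for the restriction of an object $Y$ to $R[1/f]$.

\subsection{Dilatations}

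Let $H$ be a flat separated group scheme over $R$, let $\mathcal I$ be the ideal of its unit section, and let $a\in R$ be non-zero. The \emph{dilatation} $H^{(a)}\to H$ is the spectrum of the subalgebra $\OO_H[\mathcal I/a]\subset\OO_H[1/a]$. It is functorial in $H$, and is an isomorphism over $R[1/a]$. If $H$ is smooth then $H^{(a)}$ is a smooth separated group scheme \cite[\S 3.2]{BLR}, \cite{MRR}. If $R$ has characteristic $p$ and $H$ is $\alpha_p$ or $\mu_p$, then $H^{(a)}$ is the flat group scheme $\Spec\, R[x]/(x^p)$, with law $x+y$ or $x+y+axy$.

\begin{prop}\label{p-ext}
Let $H$ be either smooth, separated and of finite type over $R$, or one of $\alpha_p$ and $\mu_p$. Let $E$ be a group stack whose underlying stack is Artin of finite presentation, and let $f\neq 0$ be such that $E[1/f]$ is a separated scheme. Then any homomorphism $H[1/f]\to E[1/f]$ extends, for $n$ large, to a morphism $H^{(f^n)}\to E$ in $\D(S)$.
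\end{prop}

\textit{Proof.} Put $H_n=H^{(f^n)}$, fix $m\geq 0$, and let $Y=\lim_n H_n^m$. The union of the algebras $\OO_H[\mathcal I/f^n]$ is $\OO_H+\mathcal I[1/f]$. It follows that $f$ acts invertibly on the ideal of the unit section of $Y$. We claim that restriction is an equivalence on spaces of pointed maps
\begin{equation}\label{e-exc}
\Map_*(Y,E)\simeq\Map_*(Y[1/f],E).
\end{equation}
For $V$ \'etale over $Y$, let $V_e\subset V$ be the preimage of the unit section and $\Phi(V)$ the fiber of $E(V)\to E(V_e)$. The morphism $\Phi(V)\to\Phi(V[1/f])$ is a morphism of truncated \'etale sheaves, so we can check on stalks that it is an equivalence. Only the points where $f$ vanishes matter.

Let $A$ be the strict henselization at such a point, $\fa$ the ideal of the unit section, and $B=A[1/f]$. As $\fa=f\fa$, it is a proper ideal of $A$. It is also an ideal of $B$, and $(B,\fa)$ is henselian. Choose $Z_\bullet\to E$ and $z$ as in \S\ref{s-pres}. The schemes $Z_k$ are affine, so $Z_\bullet(A,\fa)=Z_\bullet(B,\fa)$. Over $R[1/f]$ the matching morphisms are smooth affine morphisms of schemes. Lifting along the henselian pair $(B,\fa)$ shows that $Z_\bullet(B,\fa)$ is a trivial Kan fibration over the set $E(B,\fa)$. With \eqref{e-fib} we get $E(A,\fa)\simeq E(B,\fa)$, which proves \eqref{e-exc}.

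Since $E$ is of finite presentation, \eqref{e-exc} reads
$$\colim_n\Map_*(H_n^m,E)\simeq\Map_*(H[1/f]^m,E).$$
By the theorem of Breen and Deligne \cite[Thm. 4.5]{Sc}, an abelian sheaf $H$ has a functorial resolution whose terms are finite sums of sheaves $\ZZ[H^m]$. We divide it by the resolution of the zero group. This expresses $\Map_{\D(S)}(H_n,E)$ as the totalization of a cosimplicial space whose terms are finite products of spaces $\Map_*(H_n^m,E)$. These spaces are uniformly truncated, so totalization commutes with the colimit over $n$. We conclude that $\colim_n\Map_{\D(S)}(H_n,E)$ is the set of homomorphisms $H[1/f]\to E[1/f]$. \hfill $\Box$ \\

If $E_K$ is a group scheme, then $E[1/f]$ is a separated scheme for some $f$. Hence every homomorphism $H_K\to E_K$ extends to $H^{(a)}\to E$ for a suitable $a\neq 0$, and then for all its non-zero multiples.

\subsection{Existence of smooth models}

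We say that a smooth group scheme over an affine base \emph{has a chart} if its Lie algebra is free and its unit section lies in an affine open subscheme. This is always true Zariski locally on the base.

\begin{prop}\label{p-mod}
Let $f\neq 0$, and let $H_0$ be a smooth separated group scheme of finite type over $R[1/f]$ which has a chart. Then $H_0$ extends to a smooth separated group scheme of finite type over $R$. In particular every smooth algebraic group over $K$ has such a model.
\end{prop}

\textit{Proof.} Let $V_0$ be an affine neighborhood of the unit section and $\mathfrak b$ its augmentation ideal. Choose a basis $x=(x_1,\dots,x_g)$ of $\mathfrak b$ modulo $\mathfrak b^2$, and elements $y=(y_1,\dots,y_m)$ of $\mathfrak b^2$ such that $x$ and $y$ generate $\OO(V_0)$. There are relations $y=Q(x,y)$, where the polynomials $Q$ lie in $(x,y)^2$. The scheme defined by these relations is \'etale over $\Aa^g$ near the zero section, and so agrees there with $V_0$. After shrinking $V_0$ we thus have
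$$\OO(V_0)=R[1/f][x,y][1/u]/(y-Q), \qquad u\in 1+(x,y),$$
with the jacobian determinant of $y-Q$ with respect to $y$ invertible.

Put $x=f^nx'$ and $y=f^ny'$. For $n$ large, $u-1$ and $f^{-n}Q$ lie in $fR[x',y']$. The scheme
$$V=\Spec\, R[x',y'][1/u]/(y'-f^{-n}Q)$$
is then \'etale over $\Aa^g_R$, and $V[1/f]=V_0$. We let $H$ be obtained by gluing $H_0$ and $V$ along $V_0$.

There is a polynomial $w$ with constant term $1$ such that the group law sends $(V_0\times V_0)[1/w]$ into $V_0$. On this open, the coordinates of a product are
$$\bigl(x^{(1)}+x^{(2)}+N/w^k,\; N'/w^k\bigr),$$
where $N$ and $N'$ are polynomials without terms of degree $\leq 1$. For $n$ large, these formulas have coefficients in $R$ in the variables $x',y'$, and $w\equiv 1$ modulo $f$. The pull-back of $u$ is congruent to $1$ modulo $f$ and invertible over $R[1/f]$, so it is invertible. The law therefore extends to $(V\times V)[1/w]\to V$, and this open contains all points where $f=0$. The inverse extends in the same way.

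The group axioms hold over $R[1/f]$. Near $f=0$ they are identities between morphisms from flat schemes to the affine scheme $V$, so they hold everywhere. The unit section is closed in $H_0$ and in $V$, so $H$ is separated. \hfill $\Box$ \\

For $f\neq 0$ let $\ZZ_f$ be the extension by zero of $\ZZ$ from $\Spec\, R[1/f]$ to $S$. It is a separated \'etale group scheme, with $Hom(\ZZ_f,G)=G(R[1/f])$ and $\ZZ_f^{(a)}=\ZZ_{af}$. We denote by $\cS$ the class of finite products of groups $\ZZ_f$ and of smooth separated group schemes of finite type over $R$. A homomorphism between objects of $\cS$ is determined by its generic fiber. If $H,G\in\cS$ and $G$ is of finite type, any homomorphism $H_K\to G_K$ extends to some $H^{(a)}\to G$.

\section{Jacobians of curves over a base}

\subsection{Standard curves}

Let $B$ be an affine scheme and $C\to B$ a flat projective curve with geometrically integral fibers. Let $Y\subset C$ be a relative effective Cartier divisor of positive degree. Line bundles of degree zero trivialized along $nY$ are classified by a smooth separated group scheme $J_n$ of finite type over $B$ \cite[Ch. 8 and 9]{BLR}.

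\begin{df}
A \emph{standard curve} over $B$ is a curve $U=C-Y$, with $C$ and $Y$ as above, such that $U\to B$ is smooth and has a section, and such that all the $J_n$ have a chart.
\end{df}

Standard curves are affine and stable by base change. The proof of the next lemma is a variant of the contraction of components of a fiber (compare \cite[\S 6.7]{BLR}).

\begin{lem}\label{l-std}
Let $S$ be affine and let $V$ be an affine scheme \'etale over $\PP^1_S$. Then $V$ has an \'etale cover by standard curves over standard \'etale $S$-schemes.
\end{lem}

\textit{Proof.} It is enough to find such a neighborhood of each point $v$ which is closed in its fiber. We first work over the strict henselization $R$ of $S$ at the image of $v$. By Zariski's main theorem, $V$ is open in a scheme $\bar V$ finite over $\PP^1_R$. As $R$ is henselian, a lift of a uniformizer of the fiber at $v$ defines an effective Cartier divisor $D\subset V$, finite over $R$, whose only closed point is $v$. It is a Cartier divisor on $\bar V$ as well.

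The morphisms $H^1(\bar V,\OO((m-1)D))\to H^1(\bar V,\OO(mD))$ are surjections of finite $R$-modules, so they are bijective for $m$ large. Then $\OO(mD)$ has a global section which generates it along $D$. With the section $1$ it defines $\varphi:\bar V\to\PP^1_R$ such that $\varphi^{-1}(0)=mD$.

Over some neighborhood $L$ of the closed point of the zero section, $\varphi$ is finite and $\varphi^{-1}(L)\subset V$. It is flat there, by the fiberwise criterion, and we may assume that $\varphi_*\OO=\OO_L\oplus\OO_L^{\rho}$, the first summand being given by the unit. The complement of $L$ is proper over $R$ and misses the zero section. It is thus contained in the divisor $\Sigma$ of a non-constant monic polynomial on $\PP^1-\{0\}$, and we replace $L$ by $\PP^1_R-\Sigma$. For $N$ large, the multiplication of $\varphi_*\OO$ extends to $\OO_{\PP^1}\oplus\OO(-N\Sigma)^{\rho}$. Let $C$ be the spectrum of this algebra and $Y$ the preimage of $\Sigma$. Then $U=C-Y=\varphi^{-1}(L)$ is an open neighborhood of $v$ in $V$.

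The closed fiber of $C$ is finite and flat over $\PP^1$, so it has no embedded points and each of its components meets the preimage of $0$. This preimage is the single smooth point $v$. The closed fiber is thus geometrically integral, and so are all fibers \cite[12.2.4]{EGA}. Hensel's lemma provides a section of $U$.

All of this descends to a standard \'etale $S$-scheme $B$. After shrinking $B$, the group $J_1$ has a chart, $\OO_Y$ is free over $B$, and $\OO_Y(Y)$ is trivial. The morphism $J_n\to J_1$ is affine. The Lie algebra $H^1(C,\OO(-nY))$ of $J_n$ is an iterated extension of that of $J_1$ by the free modules $\OO_Y(-kY)$. So all the $J_n$ have a chart. \hfill $\Box$ \\

\begin{prop}\label{p-alb}
Let $R$ be a noetherian domain with fraction field $K$, and $U$ a standard curve over $R[1/f]$. Let $g:U\to G$ be an $R$-morphism to an object of $\cS$, and $h:U_K\to P$ a morphism to a smooth algebraic group over $K$. There exist $J\in\cS$ and an $R$-morphism $\alpha:U\to J$ with the following properties.
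\begin{enumerate}
\item The morphisms $g$ and $h$ factor through homomorphisms $J\to G$ and $J_K\to P$.
\item A homomorphism from $J_K$ to a group scheme is determined by its composition with $\alpha_K$.
\end{enumerate}
\end{prop}

\textit{Proof.} Let $u_0$ be a section of $U$. We will take for $J$ the product of $\ZZ_f$ with a model of some $J_n$, and $\alpha(u)=(1,[u-u_0])$. The factor $\ZZ_f$ takes care of $g(u_0)$ and $h(u_0)$, so we may assume that these are zero. The fibers of $U$ are connected, so we may also assume that $G$ is of finite type.

For fixed $n$ and large $N$, the morphism
$$s:U^N\to J_n,\qquad (u_k)\mapsto\textstyle\sum_k[u_k-u_0],$$
is an fppf cover. Indeed it is the finite flat morphism $U^N\to Sym^NU$, followed by the bundle in affine spaces of the sections of a line bundle of degree $N$ which extend its trivialization on $nY$. This gives $(2)$.

By Rosenlicht's theorem \cite[Ch. III and V]{Se}, a pointed morphism from $U_{\bar K}$ to a commutative algebraic group factors through a generalized jacobian of the smooth compactification, for a modulus supported on the boundary. For $n$ large, $J_{n,\bar K}$ maps to this jacobian by pull-back of line bundles. So $g_{\bar K}$ and $h_{\bar K}$ factor through homomorphisms defined on $J_{n,\bar K}$.

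The two pull-backs of $\sum_k g(u_k):U^N\to G$ to $U^N\times_{J_n}U^N$ therefore agree on the generic fiber. This scheme is flat over $R$ and $G$ is separated, so they agree. By descent along $s$ we get $J_n\to G[1/f]$. It is a homomorphism extending $g$, because this is true over $\bar K$. The same argument applies to $h$. Finally, $J_n$ has a smooth model by Proposition \ref{p-mod}. By Proposition \ref{p-ext} our homomorphism extends to the dilatation of this model along a power of $f$. \hfill $\Box$ \\

\subsection{Cocycles over a field}

For $U$ \'etale over a scheme $X$, let $\ZZ_U$ be the free abelian \'etale sheaf on $U$, so that $Ext^q(\ZZ_U,G)=H^q_{et}(U,G)$. We use homological indices for complexes.

\begin{lem}\label{l-field}
Let $k$ be algebraically closed and let $G$ be $\Gm$ or an abelian variety over $k$. Let $C_\bullet$ be an exact complex of \'etale sheaves on $\PP^1_k$, with $C_q=0$ for $q<0$, and $C_q=\ZZ_{U_q}$ with $U_q$ affine for $q\geq 0$. Let $\kappa:C_i\to G$ be a cocycle. There exist an integer $m\geq 1$, a bounded exact complex $P_\bullet$ of smooth algebraic groups with $P_i=G$ and $P_q=0$ for $q>i$, and a morphism of complexes $b:C_\bullet\to P_\bullet$ with $b_i=m\kappa$. If $G=\Gm$ we can take $m=1$.
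\end{lem}

\textit{Proof.} Let $Z_q\subset C_q$ be the cycles, so that we have exact sequences $0\to Z_q\to C_q\to Z_{q-1}\to 0$. The cocycle $\kappa$ factors through $Z_{i-1}$. The obstruction to extending it to $C_{i-1}$ is a class $\xi\in Ext^1(Z_{i-2},G)$.

If $G$ is an abelian variety, $H^s(U_q,G)$ is torsion for $s\geq 1$ (see \cite[\S 1.2]{To23}). By induction on $q$ so is $Ext^s(Z_q,G)$. Hence a multiple of $\kappa$ extends to $C_{i-1}$, and we take for $P_\bullet$ the identity of $G$, in degrees $i$ and $i-1$.

If $G=\Gm$, then $H^s(U_q,\Gm)=0$ for $s\geq 2$ by Tsen's theorem, and by induction $Ext^s(Z_q,\Gm)=0$ for $s\geq 2$. So $\xi$ is the restriction of a class $L\in Ext^1(C_{i-2},\Gm)=Pic(U_{i-2})$. On each component of $U_{i-2}$, the bundle $L$ extends to a bundle of degree zero on the smooth compactification. Let $A$ be the product of the jacobians of these compactifications, and let $b_{i-2}:U_{i-2}\to A$ be given by Abel--Jacobi maps. By autoduality and the Barsotti--Weil formula, $L$ is the pull-back of the class of an extension $0\to\Gm\to\widetilde A\to A\to 0$. The equality of classes in $Ext^1(Z_{i-2},\Gm)$ provides a morphism $b_{i-1}:C_{i-1}\to\widetilde A$ compatible with $\kappa$ and $b_{i-2}$. We take $P_\bullet=(\Gm\to\widetilde A\to A)$. \hfill $\Box$ \\

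\section{Cohomology of the projective line}

We fix $r\in\{2,3\}$ and an element $\sigma\in PGL_2(\ZZ)$ of order $r$, and we put
$$\Psi^i(S,E):=(\sigma-1)\,H^i(\PP^1_S,E)[1/r].$$
This is the image of the idempotent $\epsilon=1-\frac1r\sum_{k=0}^{r-1}\sigma^k$. Its formation is thus compatible with all long exact sequences and spectral sequences which are equivariant for $\sigma$. The definition makes sense for any complex of \'etale sheaves on the category of smooth $S$-schemes.

\begin{thm}\label{t-rig}
For any noetherian scheme $S$ and any $E\in\cA_S$ we have $\Psi^*(S,E)=0$.
\end{thm}

By Zariski descent and passage to the limit, it is enough to treat the case where $S$ is local. We thus work with affine schemes of finite dimension. We begin with \'etale sheaves.

\begin{lem}\label{l-et}
If $F$ is an abelian sheaf on the small \'etale site of $S$, then $\Psi^*(S,F)=0$.
\end{lem}

\textit{Proof.} Let $\pi:\PP^1_S\to S$ be the projection. If $F$ is torsion, proper base change shows that $\sigma$ acts trivially on the sheaves $\mathbb R^q\pi_*\pi^*F$, and we conclude by the Leray spectral sequence. So we may assume that $F$ is a sheaf of $\QQ$-vector spaces.

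Suppose that $F=x_*M$ for a geometric point $x$, and let $x':\PP^1_x\to\PP^1_S$ be the induced morphism. As $\pi$ is smooth we have $\pi^*F=x'_*M$ \cite[XVI 1.1]{SGA4}. A constant sheaf of $\QQ$-vector spaces on a normal scheme has no higher cohomology. Hence $x'_*M=\mathbb Rx'_*M$ and $\rg(\PP^1_S,F)=M$, with trivial action.

In general we show that $\Psi^i$ vanishes on all sheaves of $\QQ$-vector spaces by induction on $i$. By passage to the limit we may assume that $F$ is constructible. It then embeds in a finite sum $I$ of sheaves $x_*M$, and $\Psi^i(S,F)$ is a quotient of $\Psi^{i-1}(S,I/F)=0$. \hfill $\Box$ \\

It remains to treat $E\in\cC_S$, which we do by induction on $\delta=\dim S$. \emph{Until the end of the proof of Theorem \ref{t-rig} we assume that it holds for affine schemes of dimension less than $\delta$.}

\subsection{Reduction to the generic point}

For a closed immersion $\iota:S'\to S$ we write $\iota_*E$ for the complex $V\mapsto\rg(V\times_SS',E)$ on smooth $S$-schemes. It satisfies $\Psi^*(S,\iota_*E)=\Psi^*(S',E)$. If $E$ is smooth, $\iota_*E$ is connective as a complex of \'etale sheaves, and $E\to\iota_*E$ is surjective on $\pi_0$.

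\begin{lem}\label{l-comp}
Let $S=\Spec\, R$ be of dimension at most $\delta$, and let $S_\lambda$ be its reduced irreducible components. For $E\in\cC_S$ we have $\Psi^i(S,E)\simeq\prod_\lambda\Psi^i(S_\lambda,E)$.
\end{lem}

\textit{Proof.} We may assume that $E$ is smooth. Let $\iota$ be defined by an ideal $I$ of square zero, and let $\ell_E$ be the cotangent complex of $E$ at the unit section. By deformation theory, the $q$-th homotopy sheaf of the fiber of $E\to\iota_*E$ is $V\mapsto Ext^{-q}_R(\ell_E,I)\otimes_R\OO_V$. (For additivity when $q=0$, apply this to $E[1]$.) For any $R$-module $M$ we have $\rg(\PP^1_S,M\otimes_R\OO)=M$, with trivial action. So $\iota$ induces an isomorphism on $\Psi^*$, and we may assume that $S$ is reduced.

Let $I$ be the ideal of one component and $I'$ that of the union of the others. For a strict henselization $A$ of a smooth $S$-scheme we have $A=A/IA\times_{A/(I+I')A}A/I'A$. Applying a presentation $Z_\bullet$ of $E$ gives a fiber product along Kan fibrations, by \S\ref{s-pres}. We obtain an exact triangle $E\to\iota_*E\oplus\iota'_*E\to\iota''_*E$ for the three closed subschemes. The last one has dimension less than $\delta$, and we conclude by induction on the number of components. \hfill $\Box$ \\

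From now on $S=\Spec\, R$ is integral of dimension $\delta$. We denote by $K$ its function field, and by $\bar K$ an algebraic closure. A \emph{finite extension} of $S$ is a scheme $\Spec\, R'$, where $R\subset R'\subset\bar K$ and $R'$ is finite over $R$. Everything proved below for $S$ applies to its finite extensions.

\begin{lem}\label{l-fin}
Let $E\in\cC_S$ and let $\Lambda$ be a subring of $\QQ$. Suppose that for every finite extension $T$ of $S$, each element of $\Psi^*(T,E)\otimes\Lambda$ vanishes on some finite extension of $T$. Then $\Psi^*(T,E)\otimes\Lambda=0$ for all such $T$.
\end{lem}

\textit{Proof.} Otherwise, let $i$ be the least integer such that $\Psi^i(T,E)\otimes\Lambda\neq 0$ for some finite $S$-scheme $T$. By Lemma \ref{l-comp} and the induction hypothesis, we may take for $T$ a finite extension of $S$. Let $\xi\neq 0$ be an element of this group, and $T'$ a finite extension killing it.

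The algebra $\OO(T')$ is generated by roots of a monic polynomial with coefficients in $\OO(T)$. Let $T''\to T$ be the finite free cover defined by the universal splitting algebra of this polynomial. Each reduced component of $T''$ admits a $T$-morphism to $T'$. By Lemma \ref{l-comp}, $\xi$ vanishes on $T''$. But the terms of the \v{C}ech nerve of $T''\to T$ are finite over $S$. By the minimality of $i$, the descent spectral sequence shows that $\Psi^i(T,E)\otimes\Lambda\to\Psi^i(T'',E)\otimes\Lambda$ is injective. This is a contradiction. \hfill $\Box$ \\

\begin{prop}\label{p-gen}
If $E\in\cC_S$ and $E_K\simeq 0$, then $\Psi^*(S,E)=0$.
\end{prop}

\textit{Proof.} We may assume that $E$ is smooth and $t$-truncated, and that $E[1/f]\simeq 0$ for some $f\neq 0$. Let $\iota_n$ be the closed immersion defined by $f^n$, and let $F_n$ be the fiber of $E\to\iota_{n*}E$. By the induction hypothesis, $\Psi^*(S,F_n)\to\Psi^*(S,E)$ is bijective for all $n$.

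On the \'etale site of $\PP^1_S$, the homotopy sheaves of $F_n$ lie in degrees $0,\dots,t$ and are supported on $f=0$. At a point of this locus, with strict henselization $A$, the stalk of $F_n$ is $Z_\bullet(A,f^nA)$ by \eqref{e-fib}. Since $E[1/f]\simeq 0$, the morphisms $Z_k\to Z(\partial\Delta^k)$ are smooth after inverting $f$. Let $h$ be an integer given by Lemma \ref{l-elkik} for these morphisms with $k\leq t+1$, and let $n>2h$.

A map $\partial\Delta^k\to Z_\bullet(A,f^nA)$ is filled modulo $f^n$ by a degeneracy of $z$. By Lemma \ref{l-elkik} it is filled in $Z_\bullet(A,f^{n-h}A)$. So $F_n\to F_{n-h}$ is zero on all homotopy sheaves. A composite of $t+1$ such morphisms is zero on hypercohomology. As it is also bijective on $\Psi^*$, we get $\Psi^*(S,E)=0$. \hfill $\Box$ \\

In particular, a morphism of $\cC_S$ which is an equivalence over $K$ is bijective on $\Psi^*$. With Lemma \ref{l-et}, this shows that for $H\in\cS$ and $a\neq 0$ we have
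\begin{equation}\label{e-dil}
\Psi^*(S,H^{(a)})\simeq\Psi^*(S,H).
\end{equation}

\subsection{The multiplicative group and abelian varieties}

\begin{prop}\label{p-key}
Let $G$ be a smooth separated group scheme of finite type over $S$ such that $G_{\bar K}$ is $\Gm$ or an abelian variety. Then $\Psi^*(S,G)\otimes\QQ=0$. If $R$ has characteristic $p>0$, we also have $\Psi^*(S,\Gm)\otimes\ZZ_{(p)}=0$.
\end{prop}

\textit{Proof.} Let $\Lambda$ be $\QQ$ or $\ZZ_{(p)}$, according to the assertion. We work on the small \'etale site of $X=\PP^1_S$. Let $c\in(\sigma-1)H^i(X,G)$. By Lemma \ref{l-fin}, it suffices to show that $c$ becomes zero in $H^i(X,G)\otimes\Lambda[1/r]$ after a finite extension of $S$. We are therefore free to pass to finite extensions, and to multiply $c$ by integers invertible in $\Lambda$. \\

\textbf{Step 1: a cocycle for $c$.} The action of $\sigma$ on $H^i(\PP^1_{\bar K},G)\otimes\Lambda$ is trivial. Indeed, for $\Gm$ the non-zero groups are $\bar K^\times$ and $Pic=\ZZ$, and for an abelian variety all groups except $G(\bar K)$ are torsion. So we may assume that $c$ vanishes on $X[1/f]$ for some $f\neq 0$. As a morphism in the derived category, $c$ then factors as
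$$\ZZ\longrightarrow M:=\ZZ/\ZZ_{X[1/f]}\longrightarrow G[i].$$

Consider the sheaves $\ZZ_U$, where $U$ is \'etale over $X$ and is a finite disjoint union of standard curves over standard \'etale $S$-schemes. They generate the category of sheaves by Lemma \ref{l-std}, and they are noetherian objects \cite[IX 2.9]{SGA4}. Any complex in non-negative degrees quasi-isomorphic to $M$ thus receives a quasi-isomorphism from a complex of such sheaves. Hence there is a resolution $C_\bullet\to M$, with $C_q=\ZZ_{U_q}$ of this form, such that $M\to G[i]$ is given by a cocycle $\kappa:C_i\to G$.

The \'etale cohomological dimension of $X$ for sheaves of $\Lambda$-modules is finite. For $\QQ$ it is at most $\dim X$, and for $p$-primary sheaves in characteristic $p$ this is \cite[X 5.1]{SGA4}. Choose $N>i$ larger than this dimension, and let $C_{\leq N}$ be the naive truncation. The fiber of $C_{\leq N}\to M$ is a sheaf placed in degree $N$. So a multiple of $1\in H^0(X,M)$, by an integer invertible in $\Lambda$, lifts to $\gamma\in H^0(X,C_{\leq N})$. We may thus assume that $c=\kappa_*(\gamma)$.

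We now make two more finite extensions, along which we pull back $C_\bullet$, $\kappa$ and $\gamma$. A standard \'etale algebra $R[x][1/h]/(Q)$ is the product of the rings $R[1/h(x_k)]$ as soon as $Q=\prod_k(x-x_k)$. So we may assume that, for $q\leq N$, each $U_q$ is a disjoint union of standard curves over principal open subsets of $S$. Next, $C_\bullet$ is exact over $\bar K$, and Lemma \ref{l-field} provides $P_\bullet$ and $b$. We may assume that they are defined over $K$, that $P_i=G_K$, and that $b_i=\kappa_K$. \\

\textbf{Step 2: a complex of jacobians.} By induction on $q\leq N$, we construct groups $J_q\in\cS$ and morphisms
$$\alpha_q:C_q\to J_q,\qquad d:J_q\to J_{q-1},\qquad \beta_q:J_{q,K}\to P_q,\qquad \phi:J_i\to G,$$
starting from $J_{-1}=0$. The last three are homomorphisms of group schemes, and we require
$$d\alpha_q=\alpha_{q-1}d,\qquad \beta_q\alpha_q=b_q,\qquad \phi\alpha_i=\kappa.$$
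A morphism of sheaves from $C_q$ to a group scheme is the same as an $S$-morphism from $U_q$. We apply Proposition \ref{p-alb} to each standard curve in $U_q$, with $h=b_q$ and $g=\alpha_{q-1}d$, or $g=(\alpha_{i-1}d,\kappa)$ when $q=i$. We let $J_q$ be the product of the resulting groups.

By part $(2)$ of that proposition, the identities
$$d\circ d=0,\qquad \phi\circ d=0,\qquad d\beta_q=\beta_{q-1}d,\qquad \beta_i=\phi$$
hold over $K$, since they hold after composition with $\alpha$. The first two then hold over $S$. We have obtained a bounded complex $J_\bullet$ in $\cS$ and a morphism $\phi:J_\bullet\to G[i]$ of complexes of group schemes over $S$, such that
$$c=\phi_*(\alpha_*\gamma),\qquad \alpha_*\gamma\in H^0(X,J_\bullet).$$
Moreover $\phi_K$ factors through the exact complex $P_\bullet$. \\

\textbf{Step 3: $\phi$ is zero on $\Psi^*$.} By Proposition \ref{p-mod} the groups $P_q$ have smooth separated models $\cP_q$ of finite type, and we take $\cP_i=G$. We dilate these models one after the other, starting from the lowest degree, so that the differentials extend. This gives a complex $\cP_\bullet$ with generic fiber $P_\bullet$ and a morphism $\cP_\bullet\to G[i]$. For a suitable $a\neq 0$, the morphism $\beta$ extends to $J_\bullet^{(a)}\to\cP_\bullet$. The two composites
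$$J_\bullet^{(a)}\to J_\bullet\to G[i],\qquad J_\bullet^{(a)}\to\cP_\bullet\to G[i]$$
agree over $K$, so they are equal. Now $J_\bullet^{(a)}\to J_\bullet$ is bijective on $\Psi^*$ by \eqref{e-dil}, and $\Psi^*(S,\cP_\bullet)=0$ by Proposition \ref{p-gen}. Hence $\phi$ is zero on $\Psi^*$.

As $\phi$ is defined over $S$ it commutes with $\sigma$. After inverting $r$ we get $c=\epsilon c=\phi_*(\epsilon\,\alpha_*\gamma)=0$. \hfill $\Box$ \\

\subsection{End of the proof}

We call \emph{elementary} the following groups over $\bar K$: the groups $\Ga$ and $\Gm$, the groups $\ZZ/\ell$ for $\ell$ prime, abelian varieties, and in characteristic $p$ the groups $\alpha_p$ and $\mu_p$. For $E\in\cC_S$, the homotopy sheaves of $E_{\bar K}$ are group schemes of finite type \cite[\S 1.4]{To23}. They therefore have finite filtrations with elementary graded pieces.

By a model of an elementary group we mean the group scheme of the same name, or, for an abelian variety, any smooth separated model of finite type. An elementary group is \emph{good} if $\Psi^*(T,H)=0$ for each of its models $H$ over each finite extension $T$ of $S$.

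\begin{lem}\label{l-dev}
Let $E\in\cC_S$. If the homotopy sheaves of $E_{\bar K}$ have finite filtrations with good graded pieces, then $\Psi^*(S,E)=0$.
\end{lem}

\textit{Proof.} We argue by induction on the total length of the filtrations, for all finite extensions of $S$ at once. Length zero is Proposition \ref{p-gen}. Otherwise we may assume that $E$ is smooth. Let $q$ be maximal with $\pi_q(E_{\bar K})\neq 0$, and consider the first step of the filtration of this group. By Lemma \ref{l-fin} we may assume that this subgroup is defined over $K$ and has a model $H$.

The loop stack $\Omega^qE=\tau_{\geq 0}(E[-q])$ is Artin of finite presentation, and its generic fiber is the group scheme $\pi_q(E_K)$. By Proposition \ref{p-ext}, the inclusion of $H_K$ extends to some $H^{(a)}\to\Omega^qE$. This gives a morphism $H^{(a)}[q]\to E$. Its cone lies in $\cC_S$ and has smaller length. Moreover $\Psi^*(S,H^{(a)})=\Psi^*(S,H)=0$ by Proposition \ref{p-gen}. The lemma follows. \hfill $\Box$ \\

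\textit{Proof of Theorem \ref{t-rig}.} By Lemmas \ref{l-comp} and \ref{l-dev}, it remains to see that all elementary groups are good. For $\Ga$ this follows from $\rg(\PP^1_R,\OO)=R$, and the case of $\alpha_p$ is a consequence. For $\ZZ/\ell$ it is Lemma \ref{l-et}. For $\mu_p$ it follows from the Kummer sequence and the second assertion of Proposition \ref{p-key}.

Finally, let $G$ be a model of $\Gm$ or of an abelian variety. For each prime $\ell$, the generic fiber of the cone of $\ell:G\to G$ is a shift of a finite group scheme. By the previous cases and Lemma \ref{l-dev}, $\ell$ acts bijectively on $\Psi^*(S,G)$. This group is thus a $\QQ$-vector space, and it vanishes by Proposition \ref{p-key}. \hfill $\Box$ \\

\begin{cor}\label{c-P1}
Let $T$ be a noetherian scheme, $W\subset T$ a closed subset and $E\in\cA_T$. The sections $0$ and $\infty$ induce the same morphism
$$H^i_{\PP^1_W}(\PP^1_T,E)\longrightarrow H^i_W(T,E).$$
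\end{cor}

\textit{Proof.} By Theorem \ref{t-rig} for $T$ and $T-W$, the element $\sigma$ acts trivially on the source once $r$ is inverted. The automorphisms $t\mapsto 1/t$ and $t\mapsto(t-1)/t$ have orders $2$ and $3$, and both send $0$ to $\infty$. So each element of the image of $0^*-\infty^*$ is killed by a power of $2$ and by a power of $3$. \hfill $\Box$ \\

\section{Purity}

We prove a slightly more precise statement, in which the codimension in the fibers adds to any vanishing available on the base.

\begin{thm}\label{t-pur}
Let $S$ be noetherian, $W\subset S$ a closed subset, $E\in\cA_S$ and $e\in\ZZ$. Suppose that $H^i_{T_W}(T,E)=0$ for $i<e$ and all flat $S$-schemes $T$ of finite type. Let $X$ be smooth of finite type over $S$, and let $Z\subset X_W$ be a closed subset of codimension at least $d$ in each fiber of $X\to S$. Then
$$H^i_Z(X,E)=0\qquad\text{for } i<d+e.$$
\end{thm}

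\textit{Proof.} \textbf{The zero section.} Let $T$ be of finite type over $S$ and let $F\subset T$ be closed. We claim that the morphism
$$H^i_{F\times 0}(T\times\Aa^1,E)\longrightarrow H^i_{F\times\Aa^1}(T\times\Aa^1,E)$$
is zero. By excision, a class $\xi$ in the source is a class on $T\times\PP^1$ with support in $F\times 0$. Pull it back along
$$T\times\Aa^1\times\PP^1\to T\times\PP^1,\qquad (x,s,t)\mapsto(x,s+t),$$
and enlarge the support to $F\times\Aa^1\times\PP^1$. The restriction of the resulting class to $t=0$ is the image of $\xi$. Its restriction to $t=\infty$ is zero, as this section misses the original support. The claim follows from Corollary \ref{c-P1}.

The boundary morphism $H^{i-1}_{F\times\Gm}(T\times\Gm,E)\to H^i_{F\times 0}(T\times\Aa^1,E)$ is thus surjective. Applying this $d$ times we get a surjection
$$H^{i-d}_{F\times\Gm^d}(T\times\Gm^d,E)\longrightarrow H^i_{F\times 0}(T\times\Aa^d,E).$$
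When $T$ is flat and $F=T_W$, the target therefore vanishes for $i<d+e$. \\

\textbf{Smooth pairs.} Let $T$ be flat of finite type over $S$, and let $Y\subset X'$ be a closed immersion of codimension $d$ between smooth $T$-schemes of finite type. Zariski locally on $X'$, the pairs $(X',Y)$ and $(Y\times\Aa^d,Y\times 0)$ have a common \'etale neighborhood of $Y$. By excision and the first step, the complex of Zariski sheaves of cohomology with support in $Y_W$ lies in degrees $\geq d+e$. Taking supports is left exact, so the same bound holds for any closed subset of $Y_W$. \\

\textbf{The general case.} We show by noetherian induction on $Z$ that the bound holds on every open subset of $X$. Let $z$ be a generic point of $Z$, lying over $s\in S$. After a finite purely inseparable extension $k'$ of $k(s)$, the reduced closure of $z$ in the fiber becomes generically smooth. Lift $k'$ to a finite free cover $S'$ of a neighborhood of $s$, and let $z'\in X\times_SS'$ be the point above $z$.

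There are $d$ functions vanishing at $z'$ whose differentials along the fiber are independent. On a small neighborhood $X'$ of $z'$, they define a subscheme $Y$ which is smooth over $S'$ and of codimension $d$. As $z'$ is a generic point of the preimage of $Z$, we may shrink $X'$ so that $Y$ contains this preimage.

The image $X^\circ$ of $X'$ is an open neighborhood of $z$, and $X'\to X^\circ$ is an fppf cover. The terms of its \v{C}ech nerve are open in base changes of $X'$ to the flat $S$-schemes $S'\times_S\dots\times_SS'$, so the second step applies to them. By descent the bound holds for $Z$ on all open subsets of $X^\circ$. It holds for $Z-X^\circ$ by induction, and the localization sequence finishes the proof. \hfill $\Box$ \\

\begin{cor}\label{c-pur}
Let $X$ be smooth of finite type over $S$, and let $Z\subset X$ be closed of codimension at least $d$ in each fiber. If $E$ is a flat $n$-truncated group stack, then $H^i_Z(X,E)=0$ for $i<d-n$. When $n=0$ this holds over any scheme $S$, provided that $X-Z\to X$ is quasi-compact.
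\end{cor}

\textit{Proof.} Take $W=S$ and $e=-n$ in Theorem \ref{t-pur}. The last assertion is local on $S$. When $S$ is affine, $X$, $Z$, the group algebraic space $E$ and the hypotheses descend to a ring of finite type over $\ZZ$, and we pass to the limit. \hfill $\Box$ \\

\begin{cor}\label{c-loc}
Let $R\to A$ be a regular local morphism of noetherian local rings, and put $d=\dim A-\dim R$.
\begin{enumerate}
\item If $E$ is a flat $n$-truncated group stack over $R$, then $H^i_{\fm_A}(A,E)=0$ for $i<d-n$.
\item If $R$ is a discrete valuation ring and $G$ is a separated group scheme of finite type over $R$, flat or not, then $H^i_{\fm_A}(A,G)=0$ for $i<\dim A$.
\end{enumerate}
\end{cor}

\textit{Proof.} By Popescu's theorem \cite{Po}, $A$ is a filtered colimit, along local morphisms, of local rings $A_\lambda$ of smooth $R$-schemes. Let $x_1,\dots,x_d\in A$ lift a regular system of parameters of $A/\fm_RA$. For $\lambda$ large they come from $A_\lambda$, and they are part of a regular system of parameters of $A_\lambda/\fm_RA_\lambda$. The ideal $(\fm_R,x_1,\dots,x_d)$ thus defines a subset of codimension $d$ in the closed fiber of $\Spec\, A_\lambda$, whose preimage in $\Spec\, A$ is the closed point. We obtain $(1)$ from Corollary \ref{c-pur} by passing to the limit.

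For $(2)$, the closure of the generic fiber of $G$ is a flat subgroup with the same points as $G$ on flat $R$-schemes. It has the same cohomology on such schemes, so we may assume that $G$ is flat. Let $W$ be the closed point of $\Spec\, R$. As $G$ is separated, $H^0_{T_W}(T,G)=0$ for $T$ flat. We conclude as before, using Theorem \ref{t-pur} with $e=1$. \hfill $\Box$ \\

\begin{rmk}
\emph{The hypotheses of Theorem \ref{ti1} cannot be weakened in any of the following ways.}
\begin{enumerate}
\item \emph{The bound is attained by $\Ga[n]$ and the origin of $\Aa^d$.}
\item \emph{Commutativity is needed. For $d\geq 3$, the pull-back of the tangent bundle of $\PP^{d-1}$ to $\Aa^d-\{0\}$ does not extend to a vector bundle on $\Aa^d$.}
\item \emph{Smoothness cannot be replaced by the complete intersection condition. The punctured cone over a plane elliptic curve maps to the curve, and this map does not extend over the vertex.}
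\item \emph{Codimension must be measured in the fibers, even for regular schemes and affine \'etale groups. Let $X=S=\Aa^m_{\mathbb C}$ with $m\geq 3$, and let $D_1,\dots,D_m$ be the coordinate hyperplanes. Let $V\subset(\ZZ/2)^m$ be the subgroup of elements of sum zero, and let $G$ be the kernel of the morphism $V_S\to\bigoplus_k(\ZZ/2)_{D_k}$ given by the coordinates. Then $G$ is an affine \'etale group scheme, and the cokernel is $\ZZ/2$ placed at the origin. The two middle sheaves have no cohomology with support at the origin in degrees less than $4$. Hence $H^2_0(X,G)=\ZZ/2$, however large $m$ is.}
\end{enumerate}
\end{rmk}

\section{Algebraic homology and local jacobians over a base}

Let $S$ be noetherian and $X$ of finite type over $S$. The functor $E\mapsto\rg(X,E)$ is exact on the essentially small stable $\infty$-category $\cA_S$, so it is pro-representable. This leads to the following stable and relative version of the definition of \cite{To23}.

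\begin{df}
The \emph{algebraic homology of $X$ over $S$} is the object $\HH^{alg}(X/S)\in Pro(\cA_S)$ which corepresents $E\mapsto\rg(X,E)$.
\end{df}

The category $\cA_S$ is not stable by truncations, but $Pro(\cA_S)$ has a natural t-structure. Let $\cA_S^{\geq 0}$ consist of the objects of $\cA_S$ whose cohomology sheaves vanish in negative degrees. We say that $M\in Pro(\cA_S)$ is \emph{$m$-connective} if $[M,E[i]]=0$ for all $i<m$ and all $E\in\cA_S^{\geq 0}$. By \cite[Prop. 1.4.4.11]{HA}, applied to $Ind(\cA_S^{op})$, the $0$-connective objects are the connective part of a t-structure for which the objects of $\cA_S^{\geq 0}$ are coconnective. Its heart contains all flat group algebraic spaces of finite presentation. We denote its homotopy objects by $\pi_m$.

Assume now that $X$ is smooth of relative dimension $n$. Let $\Phi^d$ be the filtered set of closed subsets of $X$ of codimension at least $d$ in each fiber. We put
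$$F_d\HH^{alg}(X/S):=\lim_{Z\in\Phi^{d+1}}\HH^{alg}((X-Z)/S).$$
This is an increasing filtration, with $F_{-1}=0$ and $F_n=\HH^{alg}(X/S)$. Over a field it is the filtration by dimension of supports, indexed here by codimension. Let $Gr_d$ be the cone of $F_{d-1}\to F_d$.

\begin{thm}\label{t-jac}
The object $Gr_d$ is $d$-connective. The objects $J_d(X/S):=\pi_d(Gr_d)$ form a complex
$$J_*(X/S)=\bigl(J_n(X/S)\to\dots\to J_1(X/S)\to J_0(X/S)\bigr),$$
which is the lowest truncation of the filtered object $\HH^{alg}(X/S)$ for the Beilinson t-structure. For every flat group algebraic space $G$ of finite presentation over $S$ we have
$$Hom(J_d(X/S),G)\simeq\colim_{Z'\subset Z}H^d_{Z-Z'}(X-Z',G),$$
where $Z\in\Phi^d$ and $Z'\in\Phi^{d+1}$.
\end{thm}

\textit{Proof.} For $E\in\cA_S$, the localization sequences give
$$[Gr_d,E[i]]\simeq\colim_{Z'\subset Z}H^i_{Z-Z'}(X-Z',E).$$
If $E\in\cA_S^{\geq 0}$ and $i<d$, each term vanishes by Theorem \ref{t-pur}, applied to $X-Z'$ with $W=S$ and $e=0$. So $Gr_d$ is $d$-connective, which means that the filtered object is connective for the Beilinson t-structure. Its lowest truncation is the complex of the $\pi_d(Gr_d)$, with differentials induced by the boundary morphisms $Gr_d\to Gr_{d-1}[1]$. Finally, $G$ lies in the heart, so $Hom(\pi_d(Gr_d),G)=[Gr_d,G[d]]$. \hfill $\Box$ \\

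When $S$ is the spectrum of a perfect field, the last colimit is the sum of the groups $H^d_x(X,G)$ over the points $x$ of codimension $d$, and the differentials are those of the Cousin complex. These are the functors by which Grothendieck's complex is defined in \cite[\S 3.2]{To23}. This completes the proof of Theorem \ref{ti4}.

\begin{thebibliography}{99}

\bibitem{SGA4} M. Artin, A. Grothendieck, J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA 4)}, Lecture Notes in Math. 269, 270, 305, Springer, 1972--1973.

\bibitem{BL} B. Bhatt, J. Lurie, \emph{Absolute prismatic cohomology}, arXiv:2201.06120.

\bibitem{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{BCS} A. Bouthier, K. \v{C}esnavi\v{c}ius, F. Scavia, \emph{Generically trivial torsors under constant groups}, arXiv:2505.00505.

\bibitem{BO} D. Bragg, M. Olsson, \emph{Representability of cohomology of finite flat abelian group schemes}, arXiv:2107.11492.

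\bibitem{CS} K. \v{C}esnavi\v{c}ius, P. Scholze, \emph{Purity for flat cohomology}, Ann. of Math. 199 (2024), 51--180.

\bibitem{CTHK} J.-L. Colliot-Th\'el\`ene, R. Hoobler, B. Kahn, \emph{The Bloch--Ogus--Gabber theorem}, Fields Inst. Commun. 16 (1997), 31--94.

\bibitem{GS} P. Colmez, J.-P. Serre (eds.), \emph{Correspondance Grothendieck--Serre}, Soc. Math. France, 2001.

\bibitem{El} R. Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973), 553--603.

\bibitem{GR} O. Gabber, L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem{EGA} A. Grothendieck, J. Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV}, Publ. Math. IH\'ES 20, 24, 28, 32 (1964--1967).

\bibitem{GL} N. Guo, F. Liu, \emph{Purity and quasi-split torsors over Pr\"ufer bases}, arXiv:2301.13206.

\bibitem{HA} J. Lurie, \emph{Higher algebra}, 2017.

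\bibitem{MRR} A. Mayeux, T. Richarz, M. Romagny, \emph{N\'eron blowups and low-degree cohomological applications}, arXiv:2001.03597.

\bibitem{Po} D. Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. 104 (1986), 85--115.

\bibitem{Pr} J. P. Pridham, \emph{Presenting higher stacks as simplicial schemes}, Adv. Math. 238 (2013), 184--245.

\bibitem{Sa} S. Saito, \emph{Purity of reciprocity sheaves}, Adv. Math. 366 (2020), 107067.

\bibitem{Sc} P. Scholze, \emph{Lectures on condensed mathematics}, Bonn, 2019.

\bibitem{Se} J.-P. Serre, \emph{Groupes alg\'ebriques et corps de classes}, Hermann, 1959.

\bibitem{To11} B. To\"en, \emph{Descente fid\`element plate pour les $n$-champs d'Artin}, Compos. Math. 147 (2011), 1382--1412.

\bibitem{To23} B. To\"en, \emph{Generalized local jacobians and commutative group stacks}, arXiv preprint, August 2023.

\bibitem{TV} B. To\"en, G. Vezzosi, \emph{Homotopical algebraic geometry II: geometric stacks and applications}, Mem. Amer. Math. Soc. 193 (2008), no. 902.

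\end{thebibliography}

\end{document}
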